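\documentclass[a4paper,leqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=(\roman*),itemsep=1pt}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Char}{\mathrm{Char}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\vphi}{\varphi}

\title{Simplicity and finite factor representations\\ of Kac--Moody groups of indefinite type}
\author{Claude}
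\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the finite factor representations of split minimal Kac--Moody groups of indefinite type and rank at least three over an arbitrary field. If the field has at least four elements, we prove that the group is simple modulo its centre, and that this simple group has no extremal characters besides the trivial and the regular one. This extends the simplicity theorem of Caprace and R\'emy from large finite fields to, for instance, the rational, real and complex numbers. It contrasts with the large character spaces which Raum and Skalski found for right-angled Coxeter groups. The proofs rest on a Birkhoff decomposition at infinity, and use neither lattices nor property~(T).
\end{abstract}

\section{Introduction}

Kac--Moody groups are the infinite dimensional relatives of Chevalley groups. Tits attached such a group to every generalised Cartan matrix and every field \cite{Tit87}. It is built from root groups indexed by the half-spaces of a Coxeter group $W$, and acts strongly transitively on two buildings of type $W$. In spherical type it is, with few exceptions, simple modulo its centre. In affine type it is essentially a group of matrices over Laurent polynomials and has many congruence quotients. The remaining, indefinite type is the generic one and the least understood.

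Raum and Skalski \cite{RS20} showed that groups acting on non-affine buildings can have a representation theory very different from the classical one. For right-angled $W$ they computed the centres of the Hecke von Neumann algebras. They deduced that the quasi-regular representation on the chambers is factorial up to summands of Steinberg type, which occur exactly when a growth series of $W$ converges. They also found high-dimensional families of finite factor representations of $W$ itself, and set these against the character rigidity of arithmetic and algebraic groups \cite{Bek07,PT16,BH21,BBHP22}. A Kac--Moody group has features of both kinds. Its Weyl group may be right-angled, while over a large finite field it is a lattice in a product of two locally compact groups \cite{Rem99}. In this article we determine its finite factor representations.

The indicator function of a normal subgroup is a character, so the problem includes the question of simplicity. Completed Kac--Moody groups are known to be simple in great generality \cite{CER08,Mar14}. For the minimal groups considered here, the fundamental result is due to Caprace and R\'emy \cite{CR09}. They proved simplicity over $\mathbb F_q$ for irreducible non-affine $W$, provided that $\sum_{w\in W}q^{-\ell(w)}<\infty$. This condition makes the group a lattice, which is needed for the normal subgroup theorem of Bader, Shalom and R\'emy \cite{BS06,Rem05}. To our knowledge the question has remained open for smaller finite fields and for fields that are not algebraic over a finite field, such as $\mathbb C$. We refer to \cite{Mar18} for background.

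By a Kac--Moody group over a field $\KK$ we mean the subgroup generated by the root groups in Tits' split minimal group. For a simply connected root datum this is the whole group.

\begin{introtheorem}\label{thm:simple}
Let $G$ be a Kac--Moody group over an arbitrary field $\KK$, whose generalised Cartan matrix is indecomposable, of indefinite type and of size at least three. Let $Z$ be its centre. Then every normal subgroup of $G$ is contained in $Z$ or contains $[G,G]$. In particular, $G/Z$ is simple if $|\KK|\geq4$.
\end{introtheorem}

The Cartan matrix need not be symmetrisable. Indefinite matrices of size two have an affine Weyl group, and we prove nothing about them.

In the second part of the article we pass from normal subgroups to characters. Caprace and Thom obtained character rigidity for Kac--Moody lattices of compact hyperbolic type and rank three over large finite fields, by way of the Howe--Moore property \cite{CT26}. Our second main result removes the restrictions on the type and on the field.

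\begin{introtheorem}\label{thm:characters}
Let $G$ be as in Theorem~\ref{thm:simple}. The extremal characters of $G$ are precisely
\begin{itemize}
\item the homomorphisms $G\to\TT$, and
\item the extensions by zero of the homomorphisms $Z\to\TT$.
\end{itemize}
The latter define factor representations of type $\mathrm{II}_1$.
\end{introtheorem}

Thus the growth series, which governs both the results of \cite{RS20} and the method of \cite{CR09}, has no influence on the answer. Theorem~\ref{thm:characters} has the following consequences.

\begin{introcorollary}\label{cor:rigidity}
Let $G$ be as in Theorem~\ref{thm:simple}, assume that $|\KK|\geq4$ and put $\Gamma=G/Z$.
\begin{itemize}
\item $\Char(\Gamma)$ is the segment joining the trivial and the regular character.
\item If $M$ is a finite factor and $\pi\colon\Gamma\to\mathcal U(M)$ is a non-trivial homomorphism with $\pi(\Gamma)''=M$, then $\pi$ extends to an isomorphism $\mathrm L(\Gamma)\cong M$.
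\item If $\KK$ is countable, then every ergodic measure preserving action of $\Gamma$ on a standard probability space other than a point is essentially free.
\end{itemize}
\end{introcorollary}

Both theorems come from one observation. For an end $\xi$ of $W$, let $U^+(\xi)$ be generated by the root groups whose half-space contains $\xi$, and $U^-(\xi)$ by the other ones. We show that every non-central $g\in G$ is conjugate to an element of $U^-(\xi)\,\dot w\,U^+(\xi)$, for a suitable $\xi$ and some $w\in W$ that moves $\xi$. As a result, conjugation by this element makes the root groups near $\xi$ commute with their opposites. Decompositions along infinite sets of roots go back to Billig and Dyer \cite{BD94}, and our use of triples of disjoint roots is taken from \cite{CR09}. The passage from commutation to simplicity is the classical double commutator trick. Its tracial version is modelled on Bekka's vanishing argument \cite{Bek07} and on work of Dudko and Medynets \cite{DM14}.

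Section~\ref{sec:prelim} fixes notation and states the results we quote. The decomposition and Theorem~\ref{thm:simple} are proved in Section~\ref{sec:simple}. Section~\ref{sec:factor} contains the proofs of Theorem~\ref{thm:characters} and Corollary~\ref{cor:rigidity}, followed by examples.

\section{Preliminaries}\label{sec:prelim}

\subsection{Characters and finite factor representations}

A reference for this material is \cite{BdlH20}. A \emph{character} of a discrete group $G$ is a conjugation invariant positive definite function $\tau$ with $\tau(1)=1$. Characters form a compact convex set $\Char(G)$. The GNS construction provides a representation $\pi$ and a faithful normal trace on $M=\pi(G)''$, again denoted by $\tau$, with $\tau(\pi(g))=\tau(g)$. The character is extremal if and only if $M$ is a factor.

For $H\leq G$, let $E_H$ be the trace preserving conditional expectation onto $\pi(H)'\cap M$. It extends to the orthogonal projection onto the vectors of $\mathrm L^2(M)$ fixed under conjugation by $\pi(H)$. So $E_H(x)$ is the element of least $\|\cdot\|_2$-norm in the closed convex hull of $\{\pi(h)x\pi(h)^*\mid h\in H\}$. Similarly, the projection $p_H\in\pi(H)''$ onto the $\pi(H)$-fixed vectors is the element of least norm in the closed convex hull of $\pi(H)$. We write
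\[
\vphi_H(g)=\|E_H(\pi(g))\|_2^2 .
\]

\begin{lemma}\label{lem:phi}
The functions $\vphi_H$ have the following properties.
\begin{enumerate}
\item $|\tau(g)|^2\leq\vphi_H(g)\leq1$ and $\vphi_{xHx^{-1}}(xgx^{-1})=\vphi_H(g)$.
\item $\vphi_H(agb)=\vphi_H(g)$ if $a$ and $b$ centralise $H$.
\item $\vphi_H\leq\vphi_{H'}$ if $H'\leq H$, and $\vphi_{H_j}\to\vphi_H$ pointwise if $H_j$ increases to $H$.
\item $\bigl(\frac1n\sum_i\vphi_H(g_i)\bigr)^2\leq\frac1{n^2}\sum_{i,j}\vphi_H(g_i^{-1}g_j)$ for all $g_1,\dots,g_n\in G$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first three statements follow from the description of $E_H$. The matrix $X=(E_H(\pi(g_i^{-1}g_j)))_{ij}$ is positive. So for a scalar diagonal matrix $D=\mathrm{diag}(c_i)$ we have
\[
\sum_{i,j}\overline{c_i}c_j\vphi_H(g_i^{-1}g_j)=(\mathrm{Tr}\otimes\tau)(D^*XD\,X)\geq0 .
\]
Hence $\vphi_H$ is positive definite, and (iv) is the Cauchy--Schwarz inequality in its GNS representation.
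\end{proof}

\subsection{Coxeter systems}\label{sec:coxeter}

We follow \cite{AB08,BB05}. Let $(W,S)$ be a Coxeter system with $S$ finite and length function $\ell$. A \emph{root} is a subset of $W$ of the form $w\alpha_s$, where $\alpha_s=\{v\mid\ell(sv)>\ell(v)\}$. The complement of a root $\alpha=w\alpha_s$ is the root $-\alpha$, and the reflection $r_\alpha=wsw^{-1}$ exchanges the two. The distance $d(v,w)=\ell(v^{-1}w)$ is the number of roots containing $w$ but not $v$. If $1\in\alpha$, then $z\in\alpha$ is equivalent to $\ell(r_\alpha z)>\ell(z)$.

Two roots \emph{cross} if all four sets $\pm\alpha\cap\pm\beta$ are non-empty. If $\beta\subset\gamma\subset\alpha$, then a root crossing $\alpha$ and $\beta$ also crosses $\gamma$. Roots $\beta\subsetneq\alpha$ are \emph{strongly separated} if no root crosses both.

Roots are also unit vectors of the geometric representation of $W$, which is faithful. Its bilinear form satisfies $|(\alpha,\beta)|<1$ for crossing roots and $(\alpha,\beta)\geq1$ for $\beta\subset\alpha$. Given $\beta_0\subsetneq\beta_1$, put $t=r_{\beta_1}r_{\beta_0}$ and define their \emph{dihedral chain} by $\beta_{2i}=t^i\beta_0$ and $\beta_{2i+1}=t^i\beta_1$ for $i\in\ZZ$. Then
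\begin{equation}\label{eq:chain}
\beta_{i+1}=-r_{\beta_i}\beta_{i-1}=2(\beta_0,\beta_1)\beta_i-\beta_{i-1},
\end{equation}
and the chain is strictly increasing.

\begin{theorem}[{\cite[Theorem 14]{CR09}}]\label{thm:triple}
Let $W$ be irreducible and non-affine. If $\alpha,\beta$ are disjoint roots and $\alpha\neq-\beta$, then some root is disjoint from both.
\end{theorem}

By \cite{NR03}, the group $W$ acts on a finite dimensional CAT(0) cube complex whose half-spaces correspond to the roots, compatibly with inclusion and crossing. In particular, families of pairwise crossing roots are finite. A group acts \emph{essentially} on a cube complex if its orbits go arbitrarily deep into every half-space.

\begin{theorem}[{\cite[Lemma 2.5 and Proposition 5.1]{CS11}}]\label{thm:CS}
Let $Y$ be an unbounded finite dimensional CAT(0) cube complex whose automorphism group acts essentially and fixes no point at infinity. Assume that the hyperplanes cannot be partitioned into two non-empty families such that every member of one crosses every member of the other. Then every half-space lies between two strongly separated half-spaces.
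\end{theorem}

\subsection{Twin buildings and Kac--Moody groups}\label{sec:twin}

The facts below are standard; see \cite[Section 5.8 and Chapter 8]{AB08}. Let $G$ be a group with an RGD system $(U_\alpha)_\alpha$ of type $(W,S)$, generated by its root groups $U_\alpha$. There are subgroups $T\trianglelefteq N$ with $N/T=W$, and subgroups $B_\pm$. We write $\dot w\in N$ for a lift of $w\in W$. The sets $X_\pm=G/B_\pm$ are the chambers of two buildings, with base chambers $c_\pm$ and gallery distance $\dist$.

\begin{enumerate}[label=(G\arabic*)]
\item We have $\dot wU_\alpha\dot w^{-1}=U_{w\alpha}$, and $[U_{\alpha_s},U_{-\alpha_{s'}}]=1$ for distinct $s,s'\in S$. For $1\neq u\in U_\alpha$, the set $U_{-\alpha}uU_{-\alpha}$ contains a lift of $r_\alpha$.
\item If $w\in\alpha$, then $U_\alpha$ fixes $wc_+$, and otherwise each of its non-trivial elements moves $wc_+$. If $w\in\alpha$ and $ws\notin\alpha$, then $U_\alpha$ is transitive on the chambers other than $wc_+$ in the $s$-panel of $wc_+$. The same holds for $U_{-\alpha}$ with $c_-$ in place of $c_+$.
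\item The stabiliser of the pair $(c_-,wc_+)$ is $T\langle U_\alpha\mid w\in\alpha,\ 1\notin\alpha\rangle$.
\item Every pair of chambers of $X_+$ is in the $G$-orbit of some $(c_+,wc_+)$. The kernel of the action on $X_+$ is the centre $Z$ of $G$.
\item There is a $G$-invariant \emph{codistance} $\delta^*\colon X_-\times X_+\to W$ with $\delta^*(vc_-,wc_+)=v^{-1}w$. As $y$ runs through an $s$-panel, $\delta^*(y,x)$ takes two values $z,sz$. As $x$ runs through an $s$-panel, it takes two values $z,zs$. In both cases the longer value is taken exactly once.
\end{enumerate}

Kac--Moody groups have such a system, with $U_\alpha\cong(\KK,+)$ \cite{Tit87,Mar18}. Here a real root $\alpha$ of the Kac--Moody algebra is identified with the set $\{w\mid w^{-1}\alpha>0\}$. It has a coroot $\alpha^\vee$, and all pairings $\langle\beta,\alpha^\vee\rangle$ are integers. If $\beta\subsetneq\alpha$, then $[U_\alpha,U_\beta]$ lies in the group generated by the root groups of the real roots $i\alpha+j\beta$ with integers $i,j\geq1$. Each $\langle U_\alpha,U_{-\alpha}\rangle$ is a quotient of $\mathrm{SL}_2(\KK)$, so $G$ is perfect if $|\KK|\geq4$.

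For a Cartan matrix as in Theorem~\ref{thm:simple}, the Weyl group is irreducible, infinite and non-affine. Indeed, an affine Coxeter diagram of rank at least three is a tree with finite labels or a simply laced cycle. A Cartan matrix with such a diagram is symmetrisable and positive semidefinite.

\section{Simplicity}\label{sec:simple}

From now on, $W$ is irreducible, infinite and non-affine. In Section~\ref{sec:comb} we show that it has many ends, and that root groups near an end have large centralisers. Section~\ref{sec:geom} establishes the decomposition from the introduction, and Section~\ref{sec:proofA} deduces Theorem~\ref{thm:simple}.

\subsection{Combinatorial aspects: roots and regular ends}\label{sec:comb}

\begin{lemma}\label{lem:roots}
Let $\alpha$ be a root.
\begin{enumerate}
\item $\alpha$ contains two disjoint roots.
\item There are roots $\beta\subset\gamma\subsetneq\alpha$ with $\beta\subset r_\gamma\alpha$.
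\item There is a root $\beta\subsetneq\alpha$ strongly separated from $\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
The orbit $W\alpha$ spans the geometric representation by irreducibility, so it is infinite. Hence some root $\gamma\neq\pm\alpha$ does not cross $\alpha$. Replacing it by one of $\pm\gamma,\pm r_\alpha\gamma$, we may assume that $\gamma\subsetneq\alpha$. Theorem~\ref{thm:triple} applied to $-\alpha$ and $\gamma$ gives (i). Since $-r_\gamma\alpha\subsetneq\gamma$, it also applies to $-\gamma$ and $-r_\gamma\alpha$, which gives (ii).

For (iii) we check the hypotheses of Theorem~\ref{thm:CS}. Every root contains an infinite descending chain of roots, so the cube complex is unbounded and $W$ acts essentially. A geodesic ray starting at a vertex crosses some hyperplane, and by convexity its distance to that hyperplane then tends to infinity. The corresponding reflection exchanges the two sides, and therefore moves the endpoint of the ray.

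Suppose that the roots are partitioned into families $\Phi_1,\Phi_2$ crossing each other. Let $\beta_1\in\Phi_1$. By (ii) there are $\beta_0\subset\gamma\subsetneq\beta_1$ with $\beta_0\subset r_\gamma\beta_1$, whence
\[
(\beta_1,\beta_0)=(r_\gamma\beta_1,\beta_0)+2(\beta_1,\gamma)(\gamma,\beta_0)\geq3 .
\]
The dihedral chain $(\beta_i)$ is nested, so it lies in $\Phi_1$. For $\delta\in\Phi_2$ the numbers $c_i=(\beta_i,\delta)$ are bounded, and \eqref{eq:chain} gives $6|c_i|\leq|c_{i-1}|+|c_{i+1}|$. So they vanish, and $\Phi_1$ is orthogonal to $\Phi_2$. As the Coxeter diagram is connected, all simple roots lie in one family. They span, so the other family is empty.

We thus obtain strongly separated roots $\alpha_1\subset\alpha\subset\alpha_2$. The root $\beta=-r_{\alpha_1}\alpha_2\subsetneq\alpha_1$ is strongly separated from $\alpha_1$, and hence from $\alpha$.
\end{proof}

The only commutation relations we need are expressed by the following condition on an RGD system.
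\begin{quote}
(C) Every root $\alpha$ contains a root $\beta$ such that $[U_{\beta'},U_{\alpha'}]=[U_{-\beta'},U_{-\alpha'}]=1$ for all roots $\beta'\subset\beta$ and $\alpha'\supset\alpha$.
\end{quote}
Sums of real roots were analysed in \cite{BP95}. We give a direct argument.

\begin{proposition}\label{prop:C}
The Kac--Moody groups of Theorem~\ref{thm:simple} satisfy condition \textup{(C)}.
\end{proposition}
\begin{proof}
If $\beta\subset\alpha$, then $\langle\alpha,\beta^\vee\rangle\geq1$. Otherwise $r_\beta\alpha$ is a non-negative combination of $\alpha$ and $\beta$, so that $r_\beta\alpha\subset\alpha\cup\beta=\alpha$. This gives $r_\beta\alpha=\alpha$, and $\alpha$ would contain both $\beta$ and $-\beta$. Applying this to $-\alpha\subset-\beta$, we also get $\langle\beta,\alpha^\vee\rangle\geq1$.

Let $\beta\subset\gamma\subsetneq\alpha$ be as in Lemma~\ref{lem:roots}(ii), and let $\beta'\subset\beta$ and $\alpha'\supset\alpha$. Since $\beta'\subset r_\gamma\alpha'$ and $\beta'\subset\gamma\subset\alpha'$, we have
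\[
\langle\alpha',\beta'^\vee\rangle=\langle r_\gamma\alpha',\beta'^\vee\rangle+\langle\alpha',\gamma^\vee\rangle\langle\gamma,\beta'^\vee\rangle\geq2 .
\]
In the same way $\langle\beta',\alpha'^\vee\rangle\geq2$. Let us call a pair $\beta\subset\alpha$ \emph{wide} if these two inequalities hold for all $\beta'\subset\beta$ and $\alpha'\supset\alpha$.

Given $\alpha$, choose $\beta\subset\alpha_2\subset\alpha_1\subset\alpha$ such that the two outer pairs are wide and the middle pair is strongly separated. Let $\beta'\subset\beta$ and $\alpha'\supset\alpha$, and suppose that $\delta=i\alpha'+j\beta'$ is a real root with $i,j\geq1$. Then $\beta'\subset\delta\subset\alpha'$. The identity $2=i\langle\alpha',\delta^\vee\rangle+j\langle\beta',\delta^\vee\rangle$ forces both pairings to equal $1$.

On the other hand, $\delta$ fails to cross $\alpha_l$ for some $l\in\{1,2\}$. As $\delta$ meets $\alpha_l$ and $-\delta$ meets $-\alpha_l$, we have $\delta\subset\alpha_1$ or $\delta\supset\alpha_2$. In the first case $\langle\alpha',\delta^\vee\rangle\geq2$, and in the second $\langle\beta',\delta^\vee\rangle\geq2$. So no such $\delta$ exists. The set of real roots is stable under negation, and both commutators in (C) are therefore trivial.
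\end{proof}

\begin{notation}\label{not:setting}
In the rest of the article, $G$ is any group generated by the root groups of an RGD system of type $(W,S)$ which satisfies (C) and whose root groups have non-trivial centres. We write $\beta\ll\alpha$ if $\beta\subsetneq\alpha$ are strongly separated and satisfy the conclusion of (C). This relation is $W$-invariant, persists when $\beta$ is decreased or $\alpha$ is increased, and is equivalent to $-\alpha\ll-\beta$. By (C) and Lemma~\ref{lem:roots}(iii), for every $\alpha$ there is some $\beta\ll\alpha$.
\end{notation}

A \emph{regular end} is a set of roots of the form
\[
\xi=\{\alpha\mid\gamma_m\subset\alpha\text{ for some }m\},\qquad\text{where }\gamma_0\gg\gamma_1\gg\gamma_2\gg\dotsb .
\]
The group $W$ permutes the regular ends. Given finitely many roots in $\xi$, there is $\gamma\in\xi$ such that $\gamma\ll\alpha$ for each of them. In particular, $\xi$ does not contain two disjoint roots.

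\begin{lemma}\label{lem:ends}
Let $\xi$ be a regular end.
\begin{enumerate}
\item For every root $\alpha$, exactly one of $\pm\alpha$ lies in $\xi$.
\item If $\eta\neq\xi$ is a regular end and $x\in W$, then $F(x)=\{\alpha\in\xi\cap\eta\mid x\notin\alpha\}$ is finite.
\item There is a geodesic ray $1=v_0,v_1,\dotsc$ in $W$ such that $\alpha\in\xi$ if and only if $v_n\in\alpha$ for all large $n$. We call it a ray towards $\xi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Only finitely many roots separate two given elements of $W$, so $\bigcap_m\gamma_m=\emptyset$. For large $m$, the root $\gamma_m$ therefore contains neither $\alpha$ nor $-\alpha$. It does not cross $\alpha$ either, since $\alpha$ crosses at most one member of the chain. Hence it is contained in $\alpha$ or in $-\alpha$, proving (i).

\smallskip\noindent\textbf{Claim.} If $x\in W$ and $\gamma\in\xi$, then all but finitely many $\alpha\in\xi$ with $x\notin\alpha$ are contained in $\gamma$.

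\smallskip
Choose $m$ with $\gamma_m\subset\gamma$ and $x\notin\gamma_m$. Let $\alpha\in\xi$ satisfy $x\notin\alpha$ and $\alpha\not\subset\gamma_m$. Then $\alpha$ meets $\gamma_{m+1}$, and both $\alpha$ and $-\alpha$ meet $-\gamma_m$. If $-\alpha$ met $\gamma_{m+1}$, then $\alpha$ would cross $\gamma_m$ and $\gamma_{m+1}$. So $\gamma_{m+1}\subset\alpha$, and $\alpha$ is one of the finitely many roots separating $x$ from a fixed element of $\gamma_{m+1}$. This proves the claim.

For (ii), apply the claim to a root $\gamma\in\xi$ with $-\gamma\in\eta$. For (iii), pick $y_m\in\gamma_m$ and let $(v_n)$ be a subsequential limit of geodesics from $1$ to $y_m$. This ray enters infinitely many roots not containing $1$, and never leaves them again. Each of them contains infinitely many $y_m$, so it lies in $\xi$. By the claim, the ray eventually stays in any given $\gamma\in\xi$. The converse follows from (i).
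\end{proof}

\begin{lemma}\label{lem:move}
For all roots $\alpha,\gamma$ there is $w\in W$ with $w\alpha\subset\gamma$.
\end{lemma}
\begin{proof}
Applying Lemma~\ref{lem:ends}(i) to a regular end containing $\gamma$, we find a root $\gamma'\subset\gamma$ contained in $\alpha$ or in $-\alpha$. As $-\alpha=r_\alpha\alpha$, we may assume that $\gamma'\subset-\alpha$. Then $r_{\gamma'}\alpha\subset\gamma'$.
\end{proof}

The next lemma selects the end along which a given group element will be decomposed.

\begin{lemma}\label{lem:choice}
Let $1\neq w_0\in W$. There is a regular end $\xi$ with the following properties, where $(v_n)$ is a ray towards $\xi$.
\begin{enumerate}
\item $d(w_0,v_n)<\ell(v_n)$ for all large $n$.
\item If $w\in W$ satisfies $\ell(wv_n)<\ell(v_n)$ for all large $n$, then $w\xi\neq\xi$.
\end{enumerate}
\end{lemma}
\begin{proof}
We show that uncountably many regular ends satisfy (i), and that only countably many violate (ii).

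Let $\Psi$ be the finite set of roots containing $w_0$ but not $1$, and let $D$ be their intersection. Elements $z\in D$ satisfy $d(w_0,z)=\ell(z)-\ell(w_0)$. We first prove by induction on $\ell(v)$ that for every $v\in W$ there is $x\in W$ with $\ell(x)\leq\ell(w_0)$ and $xv\in D$. For $v=1$ take $x=w_0$. Let $xv\in D$ and $\ell(vs)>\ell(v)$. If $\ell(xvs)>\ell(xv)$, then $xvs\in D$. Otherwise the root $v\alpha_s$ contains $1$ but not $x^{-1}$. Then $x'=xvsv^{-1}$ is shorter than $x$, and $x'vs=xv\in D$.

Apply this along a ray towards some regular end $\eta$. One element $x$ occurs infinitely often, and so $\Psi\subset x\eta$. Hence $D$ contains a root $\gamma_\emptyset$. By Lemma~\ref{lem:roots}(i) we can choose, for each finite binary word $\sigma$, disjoint roots $\gamma_{\sigma0},\gamma_{\sigma1}\ll\gamma_\sigma$. The infinite binary words give uncountably many regular ends containing $\gamma_\emptyset$, and all of them satisfy (i).

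Now fix $w\in W$ and let $I$ be the finite set of roots containing $1$ but not $w^{-1}$. For large $n$,
\[
\ell(wv_n)-\ell(v_n)=d(w^{-1},v_n)-d(1,v_n)=|I\cap\xi|-|I\setminus\xi|=:b(\xi).
\]
If $w$ fixes two different regular ends $\xi,\eta$, then $wF(w^{-1})=F(1)$ in the notation of Lemma~\ref{lem:ends}(ii). So
\[
0=|F(w^{-1})|-|F(1)|=|I\cap\xi\cap\eta|-|I\setminus(\xi\cup\eta)|=\tfrac12\bigl(b(\xi)+b(\eta)\bigr).
\]
Thus $w$ fixes at most one regular end with $b(\xi)<0$. Since $W$ is countable, this finishes the proof.
\end{proof}

\subsection{Geometric aspects: a Birkhoff decomposition at infinity}\label{sec:geom}

Let $\xi$ be a regular end and $(v_n)$ a ray towards it. Put
\[
U^+(\xi)=\langle U_\alpha\mid\alpha\in\xi\rangle,\qquad U^-(\xi)=\langle U_\alpha\mid\alpha\notin\xi\rangle .
\]
By (G2), each element of $U^\pm(\xi)$ fixes $v_nc_\pm$ for all large $n$.

\begin{lemma}\label{lem:retraction}
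For every $x\in X_+$ there is a unique $\rho(x)\in W$ such that $\rho(x)c_+\in U^-(\xi)x$. The map $\rho$ has the following properties.
\begin{enumerate}
\item If $x,x'$ are $s$-adjacent, then $\rho(x')\in\{\rho(x),\rho(x)s\}$.
\item $\ell(\delta^*(c_-,x))\leq\ell(\rho(x))\leq\dist(c_+,x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Of the two roots separating $w$ from $ws$, one is not in $\xi$. By (G2), its root group moves any chamber of the $s$-panel of $wc_+$ into $\{wc_+,wsc_+\}$. Existence follows by induction along a gallery from $c_+$ to $x$.

For $v\in W$ put $\rho_v(x)=v\,\delta^*(vc_-,x)$. This map is invariant under the stabiliser of $vc_-$ and sends $wc_+$ to $w$. So $\rho(x)=\rho_{v_n}(x)$ for all large $n$. This proves uniqueness. By (G5) it also proves (i), and hence the second inequality in (ii).

For the first inequality it suffices to show that $\ell(\rho_{vs}(x))\geq\ell(\rho_v(x))$ whenever $\ell(vs)>\ell(v)$. Write $z=\delta^*(vc_-,x)$. If $\delta^*(vsc_-,x)=sz$, then $\rho_{vs}(x)=\rho_v(x)$. Otherwise the value $z$ is taken twice on the panel, so $z\in\alpha_s$ by (G5). The root $\alpha=v\alpha_s$ then contains both $1$ and $vz=\rho_v(x)$. Hence $\rho_{vs}(x)=vsz=r_\alpha\rho_v(x)$ is longer than $\rho_v(x)$.
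\end{proof}

\begin{lemma}\label{lem:fixator}
If $h\in G$ fixes $v_nc_+$ for all large $n$, then $h\in TU^+(\xi)$.
\end{lemma}
\begin{proof}
The existence argument of Lemma~\ref{lem:retraction}, applied in $X_-$, gives $u\in U^+(\xi)$ and $z\in W$ with $uhc_-=zc_-$. For large $n$ the element $uh$ fixes $v_nc_+$, so
\[
v_n=\delta^*(c_-,v_nc_+)=\delta^*(zc_-,v_nc_+)=z^{-1}v_n .
\]
Thus $uh$ fixes $c_-$ and $v_nc_+$. Every root containing $v_n$ but not $1$ lies in $\xi$, so (G3) gives $uh\in TU^+(\xi)$. Finally, $T$ normalises $U^+(\xi)$.
\end{proof}

We come to the central statement of the article.

\begin{proposition}\label{prop:birkhoff}
For every $g\in G\setminus Z$ there are a regular end $\xi$, an element $w\in W$ with $w\xi\neq\xi$ and a lift $\dot w$ such that $g$ is conjugate to an element of $U^-(\xi)\,\dot w\,U^+(\xi)$.
\end{proposition}
\begin{proof}
By (G4) we may conjugate $g$ so that $g^{-1}c_+=w_0c_+$ with $w_0\neq1$. Take $\xi$ and $(v_n)$ from Lemma~\ref{lem:choice}, and write $v_{n+1}=v_ns_n$ with $s_n\in S$. Put
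\[
x_n=gv_nc_+,\qquad z_n=\rho(x_n).
\]

\noindent\textbf{Claim 1.} There is $w\in W$ with $z_n=wv_n$ for all large $n$, and $w\xi\neq\xi$.

\smallskip
We have $\delta^*(gc_-,x_n)=v_n$. By Lemma~\ref{lem:retraction}(ii) and (G5),
\[
\ell(z_n)\geq\ell(\delta^*(c_-,x_n))\geq n-\dist(c_-,gc_-).
\]
Since $z_{n+1}\in\{z_n,z_ns_n\}$, the equality $z_{n+1}=z_n$ can hold only finitely often. So $z_nv_n^{-1}$ is eventually equal to a constant $w$. For large $n$, Lemma~\ref{lem:retraction}(ii) and Lemma~\ref{lem:choice}(i) give
\[
\ell(wv_n)\leq\dist(c_+,x_n)=\dist(g^{-1}c_+,v_nc_+)=d(w_0,v_n)<\ell(v_n).
\]
Hence $w\xi\neq\xi$ by Lemma~\ref{lem:choice}(ii).

\smallskip\noindent\textbf{Claim 2.} There is $u\in U^-(\xi)$ with $ux_n=wv_nc_+$ for all large $n$.

\smallskip
Let $\beta_n$ be the root containing $wv_{n+1}$ but not $wv_n$. These roots are pairwise different, lie in $w\xi$ and do not contain $w$. By Lemma~\ref{lem:ends}(ii), only finitely many of them lie in $\xi$. Choose $n_0$ such that $\beta_n\notin\xi$ and $z_n=wv_n$ for all $n\geq n_0$, and choose $u\in U^-(\xi)$ with $ux_{n_0}=wv_{n_0}c_+$.

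Suppose that $ux_n=wv_nc_+$ for some $n\geq n_0$. Then $ux_{n+1}$ lies in the panel $P$ containing $wv_nc_+$ and $wv_{n+1}c_+$. The group $U_{\beta_n}\leq U^-(\xi)$ is transitive on $P\setminus\{wv_{n+1}c_+\}$, so $\rho$ equals $wv_n$ on this set. But $\rho(ux_{n+1})=z_{n+1}=wv_{n+1}$. Hence $ux_{n+1}=wv_{n+1}c_+$, and the claim follows by induction.

\smallskip
By Claim 2, the element $\dot w^{-1}ug$ fixes $v_nc_+$ for all large $n$. Lemma~\ref{lem:fixator} shows that $g\in u^{-1}\dot wTU^+(\xi)$, and we absorb the factor from $T$ into the lift.
\end{proof}

\begin{remark}
Claim 2 depends on the inequality $w\xi\neq\xi$. In affine type the analogous argument produces a translation $w$, which fixes all directions at infinity, and the proof breaks down.
\end{remark}

For a root $\gamma$ we write
\[
A^+_\gamma=\langle U_\beta\mid\beta\subset\gamma\rangle,\qquad A^-_\gamma=\langle U_{-\beta}\mid\beta\subset\gamma\rangle .
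\]
If $\gamma\ll\alpha$, then $U_\alpha$ centralises $A^+_\gamma$ and $U_{-\alpha}$ centralises $A^-_\gamma$.

\begin{proposition}\label{prop:commute}
Every element of $G\setminus Z$ has a conjugate $g$ such that $gA^+_\gamma g^{-1}$ commutes with $A^-_\gamma$ for some root $\gamma$.
\end{proposition}
\begin{proof}
Take $g=u_-\dot wu_+$ as in Proposition~\ref{prop:birkhoff}, and a root $\alpha\in\xi$ with $-\alpha\in w\xi$. Each of $u_\pm$ is a product of finitely many elements of root groups. So there is $\gamma\in\xi$ such that $u_+$ centralises $A^+_\gamma$ and $u_-$ centralises $A^-_\gamma$, and such that $\gamma\ll\alpha$ and $w\gamma\subset-\alpha$. Every root $\beta\subset w\gamma$ satisfies $\gamma\ll-\beta$, so $A^+_{w\gamma}$ commutes with $A^-_\gamma$. Hence $gA^+_\gamma g^{-1}=u_-A^+_{w\gamma}u_-^{-1}$ commutes with $u_-A^-_\gamma u_-^{-1}=A^-_\gamma$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:simple}}\label{sec:proofA}

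\begin{theorem}\label{thm:normal}
Let $G$ be as in Notation~\ref{not:setting}. Every normal subgroup $K$ of $G$ that is not contained in $Z$ contains $[G,G]$.
\end{theorem}
\begin{proof}
Denote images in $G/K$ by a bar. Proposition~\ref{prop:commute}, applied to an element of $K\setminus Z$, gives a root $\gamma$ such that $\overline U_\beta$ and $\overline U_{-\beta}$ commute for all $\beta\subset\gamma$. By Lemma~\ref{lem:move}, $\overline U_\alpha$ and $\overline U_{-\alpha}$ commute for every root $\alpha$.

By (G1), the reflection $r_\alpha$ has a lift in $U_{-\alpha}U_\alpha U_{-\alpha}$. This lift normalises $\overline U_{-\alpha}$, and it also conjugates $\overline U_{-\alpha}$ onto $\overline U_\alpha$. So $\overline U_\alpha=\overline U_{-\alpha}$, and this group is abelian. For distinct $s,s'\in S$, the group $\overline U_{\alpha_s}$ commutes with $\overline U_{-\alpha_{s'}}=\overline U_{\alpha_{s'}}$. The groups $U_{\pm\alpha_s}$ generate $G$, again by (G1), so $G/K$ is abelian.
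\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simple}]
By Section~\ref{sec:twin} and Proposition~\ref{prop:C}, Theorem~\ref{thm:normal} applies to $G$. If $|\KK|\geq4$, then $G$ is perfect, and so $G/Z$ is simple.
\end{proof}

\section{Finite factor representations}\label{sec:factor}

We keep Notation~\ref{not:setting}, and fix an extremal character $\tau$ of $G$ which is not a homomorphism. Its GNS representation $\pi$ generates a factor $M\neq\mathbb C$, which is therefore not abelian. By Theorem~\ref{thm:normal} we have $\ker\pi\subset Z$. Our goal is to show that $\tau$ vanishes outside $Z$.

\subsection{Analytic aspects: averaging along a dihedral chain}

Fix roots $\beta_0\ll\beta_1$. Let $(\beta_i)_{i\in\ZZ}$ be their dihedral chain and $t=r_{\beta_1}r_{\beta_0}$. By \eqref{eq:chain} we have $\beta_i\ll\beta_{i+1}$ for all $i$. Let $Y_i$ be the centre of $U_{-\beta_i}$ and put
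\[
V=\langle Y_i\mid i\in\ZZ\rangle .
\]
This group is abelian and is centralised by every $U_{-\beta_i}$. Every lift of $t^p$ conjugates $Y_i$ onto $Y_{i+2p}$.

\begin{lemma}\label{lem:translation}
If $h\in N$ lifts $t^p$ with $p\neq0$, then $\vphi_V(h)=0$.
\end{lemma}
\begin{proof}
The map $v\mapsto vhv^{-1}h^{-1}$ is an endomorphism of $V$. Let $C$ be its image, and let $C_i\subset Y_iY_{i+2p}$ be the image of $Y_i$. The $V$-conjugates of $h$ form the coset $Ch$, so $E_V(\pi(h))=p_C\pi(h)$. We have to show that $p_C=0$.

Let $e_i$ be the projection onto the vectors fixed by all $C_j$ with $j\geq i$. These projections increase with $i$, and their infimum is $p_C$. As $\pi(h)e_i\pi(h)^*=e_{i+2p}$ and the trace is finite and faithful, they all coincide. The same argument applies to the sets of indices $j\leq i$. Hence
\begin{equation}\label{eq:tails}
p_C\in\pi(\langle Y_j\mid j\geq i\rangle)''\cap\pi(\langle Y_j\mid j\leq-i\rangle)''\qquad\text{for all }i\in\ZZ .
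\end{equation}

Let $L$ be the group of all $g\in G$ such that $\pi(g)$ commutes with $p_C$. We show that $L=G$. Let $\xi_+$ be the regular end defined by $-\beta_0\gg-\beta_1\gg\dotsb$, and let $\xi_-$ be the one defined by $\beta_0\gg\beta_{-1}\gg\dotsb$. If $\delta\in\xi_+$, then $U_\delta$ centralises $Y_j$ for all large $j$. If $-\delta\in\xi_-$, then $U_\delta$ centralises $Y_{-j}$ for all large $j$. In both cases $U_\delta\leq L$ by \eqref{eq:tails}. In particular, if $\delta\notin\xi_+\cup\xi_-$, then $L$ contains $U_\delta$ and $U_{-\delta}$, and thus a lift of $r_\delta$.

Let $\alpha$ be any root. By Lemma~\ref{lem:roots}(i) it belongs to a triple of pairwise disjoint roots. Some member $\delta$ of this triple lies in neither $\xi_+$ nor $\xi_-$. If $\delta=\alpha$, then $U_\alpha\leq L$. Otherwise $r_\delta\alpha\subset\delta$, so $r_\delta\alpha$ lies in neither end. Then $L$ contains $U_{r_\delta\alpha}$ and a lift of $r_\delta$, and again $U_\alpha\leq L$.

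So $p_C$ is central in the factor $M$. If $p_C=1$, then $C\subset\ker\pi\subset Z$. But for $1\neq v\in Y_0$, the element $vhv^{-1}h^{-1}$ is a product of non-trivial elements of $U_{-\beta_0}$ and $U_{-\beta_{2p}}$. Take $z\in W$ in exactly one of these two roots. By (G2), exactly one of the two factors fixes $zc_+$. So their product moves $zc_+$ and is not central. Hence $p_C=0$.
\end{proof}

\begin{lemma}\label{lem:root-element}
If $1\neq u\in U_{\beta_0}$, then $\vphi_V(u)=0$.
\end{lemma}
\begin{proof}
Let $m\in U_{-\beta_0}uU_{-\beta_0}$ be a lift of $r_{\beta_0}$. Since $U_{-\beta_0}$ centralises $V$, Lemma~\ref{lem:phi}(ii) gives $\vphi_V(u)=\vphi_V(m)$. Put $m_i=\dot t^{\,i}m\dot t^{-i}$. As $\dot t$ normalises $V$, we have $\vphi_V(m_i)=\vphi_V(m)$ for all $i$. The element $m_i^{-1}m_j$ lifts $t^{2(i-j)}$. So Lemmas~\ref{lem:phi}(iv) and~\ref{lem:translation}, applied to $m_1,\dots,m_n$, show that $\vphi_V(m)^2\leq1/n$ for every $n$.
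\end{proof}

\subsection{Proof of Theorem \ref{thm:characters} and Corollary \ref{cor:rigidity}}

\begin{theorem}\label{thm:vanishing}
Let $G$ be as in Notation~\ref{not:setting}. Every extremal character $\tau$ of $G$ that is not a homomorphism vanishes on $G\setminus Z$.
\end{theorem}
\begin{proof}
Let $g\notin Z$. By Proposition~\ref{prop:commute} we may assume that $gA^+_\gamma g^{-1}$ centralises $H=A^-_\gamma$ for some root $\gamma$. For $a\in A^+_\gamma$, Lemma~\ref{lem:phi} gives
\[
\vphi_H(ga)=\vphi_H(gag^{-1}\cdot g)=\vphi_H(g)\geq|\tau(g)|^2 .
\]
By Lemma~\ref{lem:phi}(iv), all $a_1,\dots,a_n\in A^+_\gamma$ therefore satisfy
\begin{equation}\label{eq:bessel}
|\tau(g)|^4\leq\frac1{n^2}\sum_{i,j}\vphi_H(a_i^{-1}a_j).
\end{equation}

Fix $n\geq1$, $\varepsilon>0$ and $1\neq u\in U_{\beta_0}$. By Lemmas~\ref{lem:root-element} and~\ref{lem:phi}(iii), there is $l\geq0$ such that $V'=\langle Y_i\mid i\leq l\rangle$ satisfies $\vphi_{V'}(u)<\varepsilon$. By Lemma~\ref{lem:roots}(i) there are pairwise disjoint roots $\gamma_1,\dots,\gamma_n\subset\gamma$, and by Lemma~\ref{lem:move} there are $w_i\in W$ with $w_i\beta_l\ll\gamma_i$. Put
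\[
a_i=\dot w_iu\dot w_i^{-1}\in U_{w_i\beta_0}\leq A^+_\gamma,\qquad H_i=\dot w_iV'\dot w_i^{-1}\leq A^-_{w_i\beta_l}\leq H .
\]
For $i\neq j$ we have $w_j\beta_l\ll\gamma_j\subset-w_i\beta_0$, so $a_i$ centralises $H_j$. Hence
\[
\vphi_H(a_i^{-1}a_j)\leq\vphi_{H_j}(a_i^{-1}a_j)=\vphi_{H_j}(a_j)=\vphi_{V'}(u)<\varepsilon .
\]
Now \eqref{eq:bessel} yields $|\tau(g)|^4\leq1/n+\varepsilon$. As $n$ and $\varepsilon$ were arbitrary, $\tau(g)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:characters}]
Central elements act as scalars in a factor representation. So by Theorem~\ref{thm:vanishing}, every extremal character is on the list. Homomorphisms to $\TT$ are clearly extremal.

Let $\tilde\chi$ be the extension by zero of a homomorphism $\chi\colon Z\to\TT$. It lies in the closed face of $\Char(G)$ consisting of the characters that restrict to $\chi$. If $\tilde\chi$ were not extremal, all extreme points of this face would be homomorphisms. By the Krein--Milman theorem, $\tilde\chi$ would then equal $1$ on $[G,G]$, forcing $[G,G]\subset Z$. This is impossible, because $G/Z$ acts faithfully and transitively on $X_+$ with non-trivial stabilisers, and so is not abelian. Finally, representatives of the infinitely many cosets of $Z$ are orthogonal in the GNS space of $\tilde\chi$. The associated finite factor is thus of type $\mathrm{II}_1$.
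\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rigidity}]
As $G$ is perfect, Theorem~\ref{thm:characters} shows that the trivial and the regular character are the only extremal characters of $\Gamma$. This gives the first statement. In the second, the trace of $M$ composed with $\pi$ is a non-trivial extremal character. It is therefore the regular one, and uniqueness of the GNS construction applies.

Let $\Gamma$ act ergodically on $(\Omega,\mu)$, preserving $\mu$. The function $g\mapsto\mu(\mathrm{Fix}(g))$ is a character, so it has a constant value $c$ on $\Gamma\setminus\{1\}$. It is the matrix coefficient of the vector $(\delta_\omega)_\omega$ in $\int_\Omega^\oplus\ell^2(\Gamma\omega)\,\mathrm d\mu(\omega)$. If $c>0$, the element of least norm in the closed convex hull of the orbit of this vector is non-zero and invariant. So the points with finite orbit have positive measure. They are fixed points because $\Gamma$ is infinite and simple, and by ergodicity $\Omega$ is a point. If $c=0$, the action is essentially free.
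\end{proof}

\begin{example}
We close with some cases covered by the results.
\begin{itemize}
\item The Kac--Moody groups of type $E_n$, $n\geq10$, over $\mathbb Q$, $\mathbb R$ or $\mathbb C$ are simple modulo their centres. These quotients have exactly two extremal characters.

\item Take the Cartan matrix of size $n\geq3$ whose off-diagonal entries all equal $-2$, so that $W=(\ZZ/2\ZZ)^{*n}$. The series $\sum_wq^{-\ell(w)}$ converges exactly when $q>n-1$. For $4\leq q\leq n-1$, the Hecke von Neumann algebra is a factor by \cite{RS20}, and the hypothesis of the simplicity theorem in \cite{CR09} fails. Theorems~\ref{thm:simple} and~\ref{thm:characters} apply to the group over $\mathbb F_q$ in both ranges of $q$.

\item Let $W$ be right-angled, and let $\KK$ have characteristic two and at least four elements. The standard lifts of the Coxeter generators embed $W$ into $G/Z$. The characters $\tau_{\mathbf a}$, $\mathbf a\in(-1,1)^S$, constructed in \cite[Section 4]{RS20} satisfy $\tau_{\mathbf a}(s)=a_s$ and $\tau_{\mathbf a}(ss')=a_sa_{s'}$ for $s\neq s'$. By Corollary~\ref{cor:rigidity}, such a character extends to $G/Z$ only if $\mathbf a=\mathbf 0$.

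\item Condition (C) is automatic when the root groups of nested roots commute. So Theorems~\ref{thm:normal} and~\ref{thm:vanishing} also apply to the groups generated by the root groups of R\'emy and Ronan's right-angled Fuchsian twinnings over mixed ground fields \cite{RR06}.
\end{itemize}
\end{example}

\end{document}
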